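\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=2em, label=(\arabic*)}
\setlist[itemize]{leftmargin=2em}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\En}{\mathcal E}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calK}{\mathcal K}
\newcommand{\Egs}{E_{GS}}
\newcommand{\dd}{\mathbf d}
\newcommand{\rd}{\partial}
\newcommand{\lmb}{\lambda}
\newcommand{\kpp}{\kappa}
\newcommand{\dlt}{\delta}
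\newcommand{\veps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\newcommand{\ageq}{\gtrsim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\vskip.5em \noindent {\bf #1.}}

\begin{document}

\title{The hyperbolic Yang--Mills equation at the threshold energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  By the Threshold Theorem of Oh and Tataru, topologically trivial solutions of the hyperbolic Yang--Mills equation on $\R^{1+4}$ are global and scatter if their energy is less than twice the ground state energy. We determine the dynamics at exactly twice the ground state energy, for the group $SU(2)$ and without any symmetry assumption.

  All such solutions are global, and each of them scatters in at least one time direction. In a direction in which it does not scatter, a solution approaches an instanton--anti-instanton pair. Then either one member of the pair concentrates exponentially fast while the other converges, or both concentrate at distinct points at the rate $1/t$. Every limiting configuration of either kind occurs. We also prove a one-pass theorem which is valid slightly above the threshold.
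\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
This paper concerns the energy critical hyperbolic Yang--Mills equation with structure group $SU(2)$. Oh and Tataru developed its local theory in every topological class in \cite{OT1}. In \cite{OT2} they proved that topologically trivial solutions with energy below $2\Egs$ are global and scatter, where $\Egs$ is the energy of the basic instanton. On the other hand, finite time blow-up occurs at energies arbitrarily close to $2\Egs$ (see \cite{KST, RR} and the discussion in \cite[Section~1.2]{OT2}).

Our goal is to understand the energy level $2\Egs$ itself. Here there is just enough energy to form an instanton and an anti-instanton at rest, and one wants to know whether such a pair can collapse in finite time, and whether it can survive a collision. The results fall into three groups.
\begin{enumerate}
\item {\it Dynamics at the threshold.} The answer to both questions is negative. Moreover, a solution which does not scatter follows one of two scenarios (Theorem~\ref{thm:main}).
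\item {\it Existence of pure pairs.} Both scenarios occur, with arbitrary limiting parameters (Theorem~\ref{thm:exist}).
\item {\it Dynamics slightly above the threshold.} A solution which leaves the vicinity of the pairs never returns, and it scatters (Theorem~\ref{thm:one-pass}).
\end{enumerate}

The rest of the introduction contains the definitions, the statements and a comparison with earlier work. Section~\ref{sec:notation} collects notation and standard tools. The proofs occupy Sections~\ref{sec:static}--\ref{sec:exist}.

\subsection{The equation and the Threshold Theorem}
We identify $\R^{4}$ with the quaternions, $SU(2)$ with the unit quaternions, and its Lie algebra with the imaginary quaternions. The inner product on the Lie algebra is $\brk{X, Y} = -\mathrm{tr}(XY)$, which is twice the Euclidean one. In the temporal gauge, a solution is a curve $A(t)$ of connections on $\R^{4}$, with curvature $F$ and electric field $E$, such that
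\begin{equation} \label{eq:ym}
  \rd_{t} A = E, \qquad \rd_{t} E = - d_{A}^{\ast} F, \qquad d_{A}^{\ast} E = 0.
\end{equation}
We write $\nrm{\cdot}$ for the $L^{2}(\R^{4})$ norm, with the convention $\abs{F}^{2} = \sum_{j<k} \abs{F_{jk}}^{2}$. The conserved energy is
\[
  \En = \nrm{E}^{2} + \nrm{F}^{2}.
\]
By a \emph{solution} we mean a finite energy solution in the sense of \cite{OT1}, that is, a limit of smooth solutions in $C_{t}(H^{1}_{loc} \times L^{2}_{loc})$ with $\En < \infty$. By \cite[Theorems~1.22 and~1.23]{OT1}, all finite energy data have a unique maximal development, which depends continuously on the data. We denote its interval of existence by $(T_{-}, T_{+})$.

Let $F^{\pm}$ be the self-dual and anti-self-dual parts of $F$, and let $\Egs = 8\pi^{2}$. The \emph{charge}
\[
  k = \Egs^{-1} \left( \nrm{F^{-}}^{2} - \nrm{F^{+}}^{2} \right)
\]
is a conserved integer. It determines the topological class, and the class is trivial when $k = 0$. A static solution with $E = 0$ is called a \emph{harmonic} connection.

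We use two results as black boxes. As in \cite{OT2}, a solution is said to \emph{scatter} if near $t = \infty$ it has a caloric gauge representative of finite $S^{1}$ norm. The definition will not be needed beyond the following statement.

\begin{theorem}[Oh--Tataru \cite{OT2}] \label{thm:OT}
  For every solution exactly one of the following holds.
  \begin{enumerate}
  \item $T_{+} = \infty$ and the solution scatters as $t \to \infty$.
  \item There are $t_{n} \to T_{+}$, points $x_{n}$ and scales $r_{n}$, with $r_{n} = o(T_{+} - t_{n})$ if $T_{+} < \infty$ and $r_{n} = o(t_{n})$ otherwise, with the following property. After gauge transformations, $r_{n} A(t_{n} + r_{n} t, x_{n} + r_{n} x)$ converges in $H^{1}_{loc}([-\frac12, \frac12] \times \R^{4})$ to a Lorentz transform of a non-flat harmonic connection of finite energy.
  \end{enumerate}
  If $k = 0$ and $\En < 2\Egs$, then the first alternative holds.
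\end{theorem}

\begin{theorem}[Gursky--Kelleher--Streets \cite{GKS}, Waldron--Yin \cite{WY}] \label{thm:gap}
  A harmonic connection with $\abs{k} = 1$ and $\En < 2\Egs$ is self-dual or anti-self-dual. There is $\veps_{0} > 0$ such that a harmonic connection with $k = 0$ and $\En \leq 2 \Egs + \veps_{0}^{2}$ is flat.
\end{theorem}

\subsection{Instanton--anti-instanton pairs}
The basic instanton \cite{BPST} and its curvature are
\begin{equation} \label{eq:bpst}
  Q^{-} = \frac{\Im (\bar{x} \, dx)}{1 + \abs{x}^{2}}, \qquad F[Q^{-}] = \frac{d\bar{x} \wedge dx}{(1 + \abs{x}^{2})^{2}}.
\end{equation}
It is anti-self-dual of charge $1$. Exchanging $x$ and $\bar{x}$ gives the anti-instanton $Q^{+}$, which is self-dual of charge $-1$. For $p = (X, \lmb) \in \R^{4} \times (0, \infty)$ let $Q^{\pm}_{p}$ be the copy of $Q^{\pm}$ with center $X$ and scale $\lmb$. The norm of its curvature is
\[
  w_{p}(x) = \frac{\sqrt{48} \, \lmb^{2}}{(\lmb^{2} + \abs{x - X}^{2})^{2}}, \qquad \nrm{w_{p}}^{2} = \Egs.
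\]
We regard $\R^{4} \times (0, \infty)$ as hyperbolic space, with boundary $\bbS^{4} = \R^{4} \cup \set{\infty}$. Let $\mathbf{s} : \R^{4} \to \bbS^{4} \subset \R^{5}$ be the inverse stereographic projection. Every nonzero density $0 \leq e \in L^{1}(\R^{4})$ has a unique \emph{conformal barycenter} $p = (X, \lmb)$, characterized by
\begin{equation} \label{eq:bary}
  \int \mathbf{s}\Big(\frac{x - X}{\lmb}\Big) e(x) \, dx = 0.
\end{equation}
This point is a nondegenerate zero, and it is equivariant under M\"obius transformations \cite{DE}. The barycenter of $w_{p}^{2}$ is $p$.

Given topologically trivial data $(A, E)$ with $\En > 0$, let $p_{\pm} = (X_{\pm}, \lmb_{\pm})$ be the barycenters of
\[
  e_{\pm} = \tfrac12 \abs{E}^{2} + \abs{F^{\pm}}^{2},
\]
and put $w_{\pm} = w_{p_{\pm}}$. We define
\begin{equation} \label{eq:kappa}
  D = \big( \lmb_{+}^{2} + \lmb_{-}^{2} + \abs{X_{+} - X_{-}}^{2} \big)^{\frac12}, \qquad
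  \kpp = \frac{\lmb_{+} \lmb_{-}}{D^{2}} = \frac{1}{2 \cosh \mathrm{dist}(p_{+}, p_{-})}.
\end{equation}
The \emph{distance to the pairs} is the gauge invariant quantity
\[
  \dd = \kpp + \nrm{E} + \sum_{\pm} \big\Vert \abs{F^{\pm}} - w_{\pm} \big\Vert.
\]
It is continuous along solutions. If $\dd$ is small, then the connection itself is close to an instanton in one region of space and to an anti-instanton in the complement; see Proposition~\ref{prop:pair}.

\subsection{The main results}
\begin{theorem}[Dynamics at the threshold] \label{thm:main}
  Let $A$ be a topologically trivial solution with $\En = 2\Egs$.
  \begin{enumerate}
  \item (Global existence) $T_{\pm} = \pm\infty$.
  \item (Inelasticity) $A$ scatters in at least one time direction.
  \item (Asymptotics) Suppose that $A$ does not scatter as $t \to +\infty$. Then $\dd(t) \simeq \kpp(t) \to 0$, and $p_{\pm}(t)$ converge to two distinct points $p_{\pm}^{\infty}$ of $\R^{4} \times [0, \infty)$. With $D_{\infty} = \abs{p_{+}^{\infty} - p_{-}^{\infty}}$, one of the following holds for large $t$:
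    \begin{enumerate}[label=(\alph*)]
    \item One of the two scales has a limit $\lmb_{\infty} > 0$, and the other one, $\lmb(t)$, satisfies
      \[
        \log \frac{1}{\lmb(t)} \simeq \frac{\lmb_{\infty}}{D_{\infty}^{2}} \, t.
      \]
    \item Both scales tend to zero, and $\lmb_{+}(t) \simeq \lmb_{-}(t) \simeq D_{\infty}^{2} / t$.
    \end{enumerate}
  \end{enumerate}
\end{theorem}

There is no further restriction on the limits.

\begin{theorem}[Existence of pure pairs] \label{thm:exist}
  Let $p_{+}^{\infty} \neq p_{-}^{\infty}$ be points of $\R^{4} \times [0, \infty)$, at least one of which lies in $\R^{4} \times \set{0}$. Then there is a topologically trivial solution with $\En = 2\Egs$ such that $\dd(t) \to 0$ and $p_{\pm}(t) \to p_{\pm}^{\infty}$ as $t \to +\infty$.
\end{theorem}

By Theorem~\ref{thm:main}, these solutions are global and scatter as $t \to -\infty$. The main step towards Theorem~\ref{thm:main} also applies above the threshold.

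\begin{theorem}[One-pass theorem] \label{thm:one-pass}
  For every $\dlt > 0$ there are $\eta, \veps_{\ast} > 0$ such that the following holds for all topologically trivial solutions with $0 < \En \leq 2\Egs + \veps_{\ast}^{2}$.
  \begin{enumerate}
  \item If $\dd(t_{0}) \leq \eta$ and $\dd(t_{1}) \leq \eta$, then $\dd \leq \dlt$ on $[t_{0}, t_{1}]$.
  \item Either $T_{+} = \infty$ and the solution scatters as $t \to \infty$, or $\dd(t) \leq \dlt$ for all $t$ close to $T_{+}$.
  \item If $\dd(t_{0}) \leq \eta$ and $\dd(t_{1}) > \dlt$ for some $t_{1} > t_{0}$, then $T_{+} = \infty$ and the solution scatters as $t \to \infty$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  The choice of the group matters. For $SU(4)$, the direct sum of an instanton and an anti-instanton is a topologically trivial static solution of energy $2\Egs$, so Theorem~\ref{thm:main}.(2) fails.
\end{remark}

\begin{remark}
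  We do not determine the sharp constants in Theorem~\ref{thm:main}.(3), and we do not prove that the solutions in Theorem~\ref{thm:exist} are unique up to symmetries.
\end{remark}

\subsection{Earlier work and the ideas of the proof}
The closest results concern equivariant solutions, for which the problem reduces to a scalar radial equation. Jendrej \cite{Je} constructed an equivariant Yang--Mills two-bubble of threshold energy. It realizes case (a) with $X_{+} = X_{-}$. Jendrej and Lawrie \cite{JL} classified threshold solutions and proved inelasticity for $k$-equivariant wave maps, $k \geq 2$; the equivariant Yang--Mills equation is a close relative of the case $k = 2$. For $k = 1$, Rodriguez \cite{Ro} showed that threshold solutions can blow up in finite time, so Theorem~\ref{thm:main}.(1) is not a general feature of threshold problems. Case (b) and the off-center solutions in case (a) have no equivariant counterpart. We do not know of an earlier description of threshold dynamics for a geometric wave equation without symmetry.

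Our overall plan comes from Duyckaerts--Merle \cite{DM}, Nakanishi--Schlag \cite{NS} and especially \cite{JL}: one proves an ejection estimate near the solitons, and combines it with a virial identity to exclude returns. Two parts of this plan need new arguments.

Near the pairs, the interaction energy is $-32\pi^{2} (4 \cos^{2}\theta - 1) \kpp^{2}$ to leading order, where $\theta$ measures the relative gauge orientation. This dipole law is well known in physics \cite{CDG}; see also \cite{Ta2}. It changes sign, so the force on the scale may vanish. However, force and torque never vanish together, a fact which also underlies the obstructions to static bubbling in \cite{Yin, WY}. We read both off from the stress tensor in the neck between the two bubbles, where the equation is almost linear. This requires neither a global gauge nor modulation equations for the orientation.

Away from the pairs, \cite{JL} obtains compactness from a nonlinear profile decomposition, which is not part of the Yang--Mills theory in \cite{OT1, OT2}. We show instead that the duration of an excursion is bounded by $\int \nrm{E}^{2} dt$. Since energy is transported at a rate $O(\nrm{E})$, this also bounds the size of the region in which the virial identity has to be applied. The selection of good times by a maximal function is borrowed from \cite{DJKM}.

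\section{Notation and conventions} \label{sec:notation}
Implicit constants in $\aleq$ and $\simeq$ are universal unless a subscript indicates otherwise. We write $\nrm{\cdot}_{p}$ for the $L^{p}$ norm, and
\[
  \veps = (\En - 2\Egs)_{+}^{1/2}, \qquad \lmb = \min(\lmb_{+}, \lmb_{-}), \qquad \mu = \kpp \lmb.
\]
From \eqref{eq:kappa} we have $\kpp D \leq \lmb \leq \kpp^{1/2} D$. A reflection of $\R^{4}$ exchanges the signs $\pm$. From now on all solutions are topologically trivial.

\subsection{Regular solutions}
We call a solution \emph{regular} if $(A, E) \in C_{t}(H^{\infty} \times H^{\infty})$. Topologically trivial data have a representative with $A \in \dot{H}^{1}$ \cite[Corollary~1.11]{OT1}. We may approximate $A$ and $E$ by test functions, and then restore the constraint by subtracting $d_{A} (d_{A}^{\ast} d_{A})^{-1} d_{A}^{\ast} E$. By the local theory and conservation of energy, on a compact time interval every solution is therefore a limit of regular ones, with $(E, F)$ converging in $C_{t} L^{2}$. Our estimates for $p_{\pm}$, $\dd$ and $E$ all allow $\veps > 0$ and pass to such limits, so it suffices to prove them for regular solutions.

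\subsection{Conservation laws}
The energy-momentum tensor has the components
\[
  T_{00} = \abs{E}^{2} + \abs{F}^{2}, \qquad T_{0j} = 2 \brk{E_{k}, F_{jk}}, \qquad
  T_{jk} = \dlt_{jk} \abs{E}^{2} - 2 \brk{E_{j}, E_{k}} + \sigma_{jk}[F],
\]
where
\[
  \sigma_{jk}[F] = 2 \brk{F_{j\ell}, F_{k\ell}} - \dlt_{jk} \abs{F}^{2} = 4 \brk{F^{-}_{j\ell}, F^{+}_{k\ell}}
\]
is symmetric and trace free. We have $\rd_{t} T_{0\beta} = \rd_{j} T_{j\beta}$ and $T_{jj} = 2\abs{E}^{2}$. Hence, for a compactly supported vector field $Y$,
\begin{equation} \label{eq:virial}
  \frac{d}{dt} \Big( - \int Y_{j} T_{0j} \, dx \Big) = \int \rd_{k} Y_{j} \, T_{jk} \, dx.
\end{equation}
By the Bianchi identity, $\rd_{t} E = -2 d_{A}^{\ast} F^{\pm}$. Therefore $\rd_{t} e_{\pm}$ is the divergence of a vector field of size $O(\abs{E} \abs{F})$, and $\int e_{\pm} = \En / 2$. When $\dd$ is small, the derivative of \eqref{eq:bary} in $p$ is $\lmb_{\pm}^{-1}$ times a uniformly invertible matrix. Differentiating \eqref{eq:bary} in time, we obtain
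\begin{equation} \label{eq:param}
  \abs{\dot{X}_{\pm}} + \abs{\dot{\lmb}_{\pm}} \aleq \nrm{E} \qquad \text{whenever $\dd$ is small.}
\end{equation}

\subsection{Connections of finite energy}
We use the following standard facts. The norms $\nrm{F}$ and $\nrm{A - A'}_{4}$ are conformally invariant, so we pass freely between $\R^{4}$ and $\bbS^{4}$.

\begin{itemize}
\item {\it Removal of singularities.} An $H^{1}_{loc}$ connection of finite energy on the complement of a finite set extends to an $H^{1}$ connection on a bundle over $\bbS^{4}$, and its charge is an integer \cite{U3}. If it is harmonic, then the extension is smooth in a suitable gauge \cite{U1, U2}. If it is (anti-)self-dual with $\abs{k} = 1$, then it is gauge equivalent to some $Q^{\pm}_{p}$ \cite{AHS}.

\item {\it Cutting along an annulus.} Let $K' \Subset K$ be annuli. If $m = \nrm{F}_{L^{2}(K)}$ is small, then there is a gauge on $K'$ with $\nrm{A}_{H^{1}(K')} \aleq_{K, K'} m$; see \cite{U2} and \cite[\S 4.4]{DK}. Multiplying this potential by a cutoff, we obtain two connections on $\bbS^{4}$. Each agrees with $A$ on one side of $K$, is flat on the other side, and has curvature $O(m)$ in $L^{2}(K)$.

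\item {\it The Chern--Simons identity.} Let $CS(A) = \brk{A \wedge dA} + \frac13 \brk{A \wedge [A \wedge A]}$, so that $d \, CS(A) = \brk{F \wedge F} = (\abs{F^{+}}^{2} - \abs{F^{-}}^{2}) \, dx$. If $\zeta$ equals $1$ on one side of $K'$ and $0$ on the other, then in any $H^{1}$ gauge on $K'$,
  \begin{equation} \label{eq:cs}
    \int \zeta \brk{F \wedge F} + \int d\zeta \wedge CS(A) \in \Egs \mathbb{Z}.
  \end{equation}

\item {\it Weak limits.} A sequence of connections of bounded energy has a subsequence which, away from a finite set $\Sigma \subset \bbS^{4}$, converges weakly in $H^{1}$ in suitable local gauges \cite{U2, Se}. The limit $A_{\infty}$, which we call a \emph{weak limit}, has finite energy. Since $CS$ is weakly continuous, \eqref{eq:cs} gives
  \begin{equation} \label{eq:atoms}
    \brk{F_{n} \wedge F_{n}} \rightharpoonup \brk{F_{\infty} \wedge F_{\infty}} + \Egs \sum_{y \in \Sigma} k_{y} \dlt_{y}, \qquad k_{y} \in \mathbb{Z}.
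  \end{equation}
\end{itemize}
A \emph{rescaled weak limit} of $A_{n}$ is a weak limit of $r_{n} A_{n}(x_{n} + r_{n} \, \cdot)$ for some $x_{n}$ and $r_{n}$.

\section{Connections close to a pair} \label{sec:static}
Time plays no role in this section. We begin with the stability of a single instanton, which follows from the method of Taubes \cite{Ta1}.

\begin{lemma} \label{lem:stab}
  If $A$ has charge $1$ and $\nrm{F^{+}}$ is small enough, then there is a connection $Q$, gauge equivalent to some $Q^{-}_{p}$, such that
  \[
    \nrm{A - Q}_{4} + \nrm{F - F[Q]} \aleq \nrm{F^{+}}.
  \]
\end{lemma}
\begin{proof}
  Consider a sequence with $\nrm{F_{n}^{+}} \to 0$. Normalize it by M\"obius transformations so that the barycenter of $\abs{F_{n}}^{2}$ is $(0, 1)$. By \eqref{eq:atoms}, the limit of the measures $\abs{F_{n}}^{2} dx$ is $\abs{F_{\infty}}^{2} dx$ plus atoms whose masses are multiples of $\Egs$. The total mass is $\Egs$, and the normalization forbids a single atom. So there are no atoms, $A_{\infty}$ is gauge equivalent to $Q^{-}$, and the curvatures converge strongly.

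  It follows that the Coulomb gauge potentials on a fixed cover of $\bbS^{4}$ by small balls converge strongly in $H^{1}$. On slightly smaller balls the transition maps converge in $H^{2} \cap C^{0}$ \cite[Lemmas~3.16 and~3.17]{OT1}. Patching the gauges, we get $A_{n} \to Q^{-}$ in $H^{1}(\bbS^{4})$.

  We may thus assume that $A = Q^{-} + \beta$ with $\beta$ small in $H^{1}(\bbS^{4})$. The operator $d^{+}_{Q^{-}} : H^{1} \to L^{2}$ has a bounded right inverse $P$ \cite{AHS}. The equation $F^{+}[A + Ph] = 0$ reads
  \[
    h + [\beta \wedge Ph]^{+} + \tfrac12 [Ph \wedge Ph]^{+} = - F^{+}.
  \]
  By the contraction principle it has a solution with $\nrm{h} \aleq \nrm{F^{+}}$. We take $Q = A + Ph$.
\end{proof}

Next we show that at the threshold the whole error is controlled by $\kpp$. Let
\[
  \Omega_{\pm} = \set{ w_{\mp} < 2 w_{\pm} }.
\]
These two sets cover $\R^{4}$.

\begin{proposition} \label{prop:pair}
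  Suppose that $\dd$ and $\veps$ are small enough. Then there are connections $Q_{\pm}$ on $\Omega_{\pm}$, gauge equivalent there to $Q^{\pm}_{p'_{\pm}}$ for some $p'_{\pm}$, such that
  \begin{equation} \label{eq:pair}
    \nrm{A - Q_{\pm}}_{L^{4}(\Omega_{\pm})} + \nrm{F - F[Q_{\pm}]}_{L^{2}(\Omega_{\pm})} + \mathrm{dist}(p'_{\pm}, p_{\pm}) \aleq \kpp + \veps.
  \end{equation}
  Moreover,
  \begin{equation} \label{eq:coercive}
    \dd + \big\Vert \min(\abs{F^{+}}, \abs{F^{-}}) \big\Vert \aleq \kpp + \veps.
  \end{equation}
\end{proposition}
\begin{proof}
  Only $F$ and the measure $\abs{E}^{2} dx$ enter the argument, so we may apply a M\"obius transformation and assume that $p_{\pm} = (0, e^{\pm \ell})$. Then $\kpp \simeq e^{-2\ell}$, and $\Omega_{-}$ and the complement of $\Omega_{+}$ are balls of radius close to $2^{1/4}$ and $2^{-1/4}$. Let $N$ be a large universal integer, let $\dd$ be small depending on $N$, and put
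  \[
    K_{j} = \set{e^{j} < \abs{x} < e^{j+1}}, \qquad m_{j} = \nrm{F}_{L^{2}(K_{j})}, \qquad \abs{j} \leq N.
  \]
  We have $\nrm{w_{\pm}}_{L^{2}(K_{j})} \aleq_{N} \kpp$, so each $m_{j}$ is small.

  Cut $A$ along $K_{j}$. The inner connection $A^{in}$ and the outer connection $A^{out}$ have charges close to $1$ and $-1$, hence equal to these values. Their energies add up to at most $\nrm{F}^{2} + C m_{j}^{2}$. Therefore
  \[
    \nrm{E}^{2} + 2 \nrm{F^{+}[A^{in}]}^{2} + 2 \nrm{F^{-}[A^{out}]}^{2} \leq \veps^{2} + C m_{j}^{2}.
  \]
  By Lemma~\ref{lem:stab}, $A^{in}$ and $A^{out}$ are within $O(m_{j} + \veps)$ of an instanton and an anti-instanton, with parameters $p'_{-}$ and $p'_{+}$. In particular $\nrm{\abs{F^{\pm}} - w_{p'_{\pm}}} \aleq m_{j} + \veps$. By nondegeneracy of the barycenter, $\mathrm{dist}(p'_{\pm}, p_{\pm}) \aleq m_{j} + \veps$. Thus
  \begin{equation} \label{eq:mj}
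    \nrm{E} + \sum_{\pm} \big\Vert \abs{F^{\pm}} - w_{\pm} \big\Vert \leq C (m_{j} + \veps),
  \end{equation}
  with $C$ independent of $j$ and $N$.

  Choose $j$ so that $m_{j}$ is least. The annuli are disjoint, so \eqref{eq:mj} gives
  \[
    N m_{j}^{2} \leq \sum_{i} m_{i}^{2} \leq C (m_{j} + \veps)^{2} + C_{N} \kpp^{2}.
  \]
  For $N$ large this yields $m_{j} \aleq \kpp + \veps$. Hence $\dd \aleq \kpp + \veps$, and $m_{i} \aleq \kpp + \veps$ for all $\abs{i} \leq N$. Cutting along $K_{1}$ gives $Q_{-}$, and cutting along $K_{-2}$ gives $Q_{+}$. Finally, \eqref{eq:pair} shows that $F^{\mp}$ is $O(\kpp + \veps)$ in $L^{2}(\Omega_{\pm})$, which completes the proof of \eqref{eq:coercive}.
\end{proof}

At the threshold, the presence of one bubble forces the presence of a pair.

\begin{lemma} \label{lem:one-two}
  Let $(A_{n}, E_{n})$ be topologically trivial data with $\veps_{n} \to 0$. If $A_{n}$ has a rescaled weak limit which is harmonic and not flat, then $\dd_{n} \to 0$ along the corresponding subsequence.
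\end{lemma}
\begin{proof}
  We have $\nrm{F_{n}^{\pm}}^{2} = \frac12 (\En_{n} - \nrm{E_{n}}^{2}) \leq \Egs + o(1)$, so the limit obeys $\nrm{F_{\infty}^{\pm}}^{2} \leq \Egs$. Its charge is not zero, by Theorem~\ref{thm:gap}. After a reflection we may assume that the charge is positive. Then $F_{\infty}^{+} = 0$ and $\abs{F_{\infty}} = w_{p}$ for some $p$. It follows that
  \[
    \nrm{E_{n}} \to 0, \qquad \abs{F_{n}^{-}} \to w_{p} \text{ in } L^{2}, \qquad \nrm{F_{n}^{+}}^{2} \to \Egs.
  \]
  By \eqref{eq:atoms}, $\abs{F_{n}^{+}}^{2} dx$ converges to $\Egs \dlt_{y}$ for a single point $y \in \bbS^{4}$. Cut $A_{n}$ along annuli which shrink to $y$ slowly. The piece containing $y$ has charge $-1$, and its anti-self-dual curvature tends to zero. Lemma~\ref{lem:stab} gives $\nrm{\abs{F_{n}^{+}} - w_{q_{n}}} \to 0$ for some $q_{n}$, and necessarily $q_{n} \to y$. The barycenters $p_{-}$ and $p_{+}$ are at distance $o(1)$ from $p$ and $q_{n}$. Hence $\dd_{n} \to 0$.
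\end{proof}

\section{Dynamics close to a pair} \label{sec:near}
In this section we consider time intervals on which
\begin{equation} \label{eq:near}
  \dd \leq \dlt, \qquad \veps \leq \dlt \kpp,
\end{equation}
with $\dlt$ small. By \eqref{eq:coercive} and \eqref{eq:param}, on such intervals
\begin{equation} \label{eq:slow}
  \dd \simeq \kpp, \qquad \abs{\dot{X}_{\pm}} + \abs{\dot{\lmb}_{\pm}} \aleq \nrm{E} \aleq \kpp, \qquad
  \abs{\dot{\kpp}} \aleq \frac{\kpp^{2}}{\lmb}, \qquad \abs{\dot{\mu}} \aleq \kpp^{2}.
\end{equation}
Our aim is to show that the parameters can travel only a short distance while \eqref{eq:near} holds.

\subsection{The force across the neck}
Fix $\Lambda \geq 2$ and $N \geq 1$, and assume that $\lmb_{-} \leq \Lambda \lmb_{+}$. The fields of the two bubbles have the same size at distance
\[
  \rho = \lmb_{-} \kpp^{-1/2} = D (\lmb_{-} / \lmb_{+})^{1/2}
\]
from $X_{-}$. Let $r_{0} = (10 \sqrt{\Lambda})^{-1}$. Fix a smooth nonincreasing function $\chi_{0}(r)$ which equals $1$ for $r \leq e^{-N} r_{0}$, vanishes for $r \geq r_{0}$, and obeys $\abs{r \chi_{0}'} \leq 2/N$. Put
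\[
  \chi = \chi_{0}(\abs{x - X_{-}} / \rho).
\]
For small $\dlt$ the support of $\chi$ lies in $\Omega_{-}$, and the energy on the support of $\nabla \chi$ is $O_{\Lambda, N}(\kpp^{2})$. For a quaternion $q$, the vector field $x \mapsto qx$ is a combination of a dilation and a rotation. We define
\[
  \Phi_{q}(t) = \int \rd_{k} \chi \, \big(q (x - X_{-})\big)_{j} \, \sigma_{jk}[F] \, dx.
\]
Thus $\Phi_{1}$ is the force on the scale of the instanton, and $\Phi_{q}$ with $q$ imaginary is a torque.

\begin{lemma} \label{lem:neck}
  Consider a sequence of solutions on compact intervals $J_{n}$, which obey $\lmb_{-} \leq \Lambda \lmb_{+}$ and \eqref{eq:near} with $\dlt = \dlt_{n} \to 0$. Suppose that, with $\rho$ and $\lmb$ evaluated at some time in $J_{n}$,
  \begin{equation} \label{eq:window}
    \abs{J_{n}} / \rho \to \infty, \qquad \int_{J_{n}} \nrm{E} \, dt = o(\lmb).
  \end{equation}
  Then there is a quaternion $\mathbf{f}$ with $\abs{\mathbf{f}} \geq 64 \pi^{2}$ such that, along a subsequence,
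  \begin{gather}
    \limsup_{n} \Big\vert \frac{1}{\abs{J_{n}}} \int_{J_{n}} \kpp^{-2} \Phi_{q} \, dt - \Re(q \mathbf{f}) \Big\vert \leq \frac{C \abs{q}}{N}, \label{eq:force} \\
    \limsup_{n} \, \sup_{J_{n}} \kpp^{-2} \nrm{E}^{2} \leq \tfrac12 \Re \mathbf{f}. \label{eq:kinetic}
  \end{gather}
  The constant $C$ is universal. The bound \eqref{eq:force} also holds if $\chi$ and $X_{-}$ are frozen at any time in $J_{n}$.
\end{lemma}

\begin{proof}
  By \eqref{eq:slow} and \eqref{eq:window}, the parameters $p_{\pm}$ vary by $o(\lmb)$ on $J_{n}$. Hence $\kpp$, $\rho$ and $\lmb$ are constant up to factors $1 + o(1)$, and freezing $\chi$ and $X_{-}$ changes $\Phi_{q}$ by $o(\kpp^{2})$. We work with the frozen quantities. Let $t_{n} \in J_{n}$ be a time at which $\nrm{E}$ is largest, and normalize $X_{-}(t_{n}) = 0$ and $\rho(t_{n}) = 1$. In what follows $\kpp$ means $\kpp(t_{n})$.

  \pfstep{Step~1: The limiting field} We now have $\lmb_{-} = \kpp^{1/2}$, $\lmb_{+} = D^{2} \kpp^{1/2}$ and $D \geq \Lambda^{-1/2}$. Along a subsequence, either $D$ is bounded and $X_{+} \to y$ with $\abs{y} \geq \Lambda^{-1/2}$, or $D \to \infty$. In the second case we put $y = \infty$. Locally uniformly in $U = \R^{4} \setminus \set{0, y}$,
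  \[
    \kpp^{-1} w_{-} \to \frac{\sqrt{48}}{\abs{x}^{4}}, \qquad
    \kpp^{-1} w_{+} \to \frac{\sqrt{48} \, \abs{y}^{4}}{\abs{x - y}^{4}},
  \]
  where the last expression means $\sqrt{48}$ if $y = \infty$. In particular $F = O(\kpp)$ in $L^{2}_{loc}(U)$.

  Exhaust $\bbS^{4} \setminus \set{0, y}$ slowly by annuli. On them we choose time independent gauge transformations so that $A(t_{n}) \to 0$ in $L^{4}_{loc}(U)$. The gauge is still temporal, so \eqref{eq:window} gives
  \begin{equation} \label{eq:A-small}
    \sup_{t \in J_{n}} \nrm{A(t) - A(t_{n})} = o(\lmb), \qquad A(t) \to 0 \text{ in } L^{2}_{loc}(U) \text{ uniformly on } J_{n}.
  \end{equation}

  Let $Q_{\pm}(t)$ be given by Proposition~\ref{prop:pair}, and let $U_{\pm} \subseteq U$ be the limits of $\Omega_{\pm}$. These sets are connected. By \eqref{eq:pair}, $Q_{\pm}(t_{n}) \to 0$ in $L^{4}_{loc}(U_{\pm})$. The explicit connections $Q^{\pm}_{p'_{\pm}}$ also tend to zero locally, provided that we use the singular gauge when the limiting center is finite, and the radial gauge about $0$ when it is not. The gauge transformation between the two representatives therefore converges to a constant along a subsequence. From \eqref{eq:bpst} we conclude that
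  \begin{equation} \label{eq:h}
    \kpp^{-1} F[Q_{\pm}(t_{n})] \to h^{\pm} \quad \text{in } L^{2}_{loc}(U_{\pm}).
  \end{equation}
  Here $h^{-}$ is closed and anti-self-dual on $\R^{4} \setminus \set{0}$, $h^{+}$ is closed and self-dual on $\R^{4} \setminus \set{y}$, and $\abs{h^{\pm}} = \lim \kpp^{-1} w_{\pm}$. After a constant gauge transformation,
  \begin{equation} \label{eq:h-form}
    h^{-} = \frac{x \, (d\bar{x} \wedge dx) \, \bar{x}}{\abs{x}^{6}}, \qquad
    h^{+}(0) = u \, (dx \wedge d\bar{x}) \, \bar{u},
  \end{equation}
  for a unit quaternion $u$. We put $h = h^{+} + h^{-}$ and
  \[
    \mathbf{f} = 64 \pi^{2} \big( 4 (\Re u) u - 1 \big).
  \]
  Since $\abs{4 (\Re u) u - 1}^{2} = 1 + 8 (\Re u)^{2}$, we have $\abs{\mathbf{f}} \geq 64\pi^{2}$.

  \pfstep{Step~2: The orientation does not change on $J_{n}$} We claim that \eqref{eq:h} holds, with the same limit, for any other times $t'_{n} \in J_{n}$. Fix a sign and let $Q = Q_{\pm}(t_{n})$, $w = \abs{F[Q]}$ and $\varphi = F[Q] / w$. Define $Q'$, $w'$, $\varphi'$ in the same way at $t'_{n}$. Formula \eqref{eq:bpst} gives
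  \[
    \rd_{j} \varphi + [Q_{j}, \varphi] = \Gamma_{j}(\nabla \log w) \, \varphi,
  \]
  where each $\Gamma_{j}$ is a fixed linear map into the skew-symmetric endomorphisms of $\Lambda^{2} \R^{4}$. (This says that the curvature of the instanton is parallel on the round sphere.) The identity is gauge covariant and holds for $\varphi'$ as well. Hence $\psi = \abs{\varphi - \varphi'}$ satisfies
  \[
    \abs{\nabla \psi} \aleq \abs{Q - Q'} + \abs{\nabla \log (w / w')}.
  \]
  By \eqref{eq:pair} and \eqref{eq:A-small}, $Q - Q'$ is the sum of a term of size $O(\kpp)$ in $L^{4}$ and a term of size $o(\lmb)$ in $L^{2}$. The parameters of $Q$ and $Q'$ differ by $O(\kpp \lmb_{\pm}) + o(\lmb)$. Let $B \subseteq \Omega_{\pm}(t_{n}) \cap \Omega_{\pm}(t'_{n})$ be a ball of radius $r \aleq \lmb_{\pm} + \mathrm{dist}(B, X_{\pm})$. By the Poincar\'e inequality, the mean oscillation of $\psi$ on $B$ is at most
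  \begin{equation} \label{eq:osc}
    C r^{-1} \nrm{\nabla \psi}_{L^{2}(B)} \aleq \kpp + o(\lmb) / r.
  \end{equation}

  Start with such a ball of radius $\simeq \lmb_{\pm}$ at distance $O(\lmb_{\pm})$ from $X_{\pm}$, and rescale it to unit size. In the gauge in which $Q$ is the explicit connection, $Q' - Q \to 0$ in $L^{2}$. The gauge transformations from $Q'$ to its explicit form are then bounded in $H^{1}$, so $F[Q']$ is precompact in $L^{2}$. As $F[Q'] - F[Q] \to 0$ in distributions, the mean of $\psi$ on this ball tends to zero.

  We can reach any fixed point of $U_{\pm}$ by a chain of overlapping balls of the above type, in which neighbors have comparable radii. The radii first grow geometrically from $\lmb_{\pm}$; for the sign $+$ and $y = \infty$ they then decrease geometrically from $D$ to $1$. The chain has $O(\log (D/\lmb)) = O(\log \kpp^{-1})$ balls, and the sum of their reciprocal radii is $O(\lmb^{-1})$. Summing \eqref{eq:osc} along the chain, we find that $\psi \to 0$ in $L^{1}_{loc}(U_{\pm})$. Since $\psi$ is bounded and $w'/w \to 1$, the claim follows.

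  Now $\nrm{\min(\abs{h^{+}}, \abs{h^{-}})} \aleq 1$. Together with \eqref{eq:pair}, the claim shows that $g_{n}(t) = \kpp^{-1} F(t) - h$ obeys
  \begin{equation} \label{eq:g}
    \limsup_{n} \, \sup_{t \in J_{n}} \nrm{g_{n}(t)}_{L^{2}(K)} \leq C \quad \text{for every compact } K \subset U,
  \end{equation}
  with a universal constant.

  \pfstep{Step~3: The average force} Let $\bar{g}$ be a weak limit of the averages of $g_{n}$ over $J_{n}$. By \eqref{eq:g}, $\bar{g} \in L^{2}(\R^{4})$. Average the equations $d_{A} F = 0$ and $d_{A}^{\ast} F = - \rd_{t} E$ over $J_{n}$ and divide by $\kpp$. The commutator terms tend to zero in $L^{1}_{loc}(U)$ by \eqref{eq:A-small}, and the contribution of $\rd_{t} E$ is $O(\abs{J_{n}}^{-1})$ in $L^{2}$. Hence $d \bar{g} = 0$ and $d^{\ast} \bar{g} = 0$ in $U$. A distribution in $H^{-1}(\R^{4})$ with finite support vanishes, so these equations hold on $\R^{4}$. Therefore $\bar{g} = 0$.

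  Expand $\sigma[h + g_{n}]$ in the definition of $\Phi_{q}$. The average of the terms linear in $g_{n}$ tends to zero. The quadratic terms contribute $O(\abs{q}/N)$, by \eqref{eq:g} and $\abs{x} \abs{\nabla \chi} \leq 2/N$. The vector field $(qx)_{j} \sigma_{jk}[h]$ is divergence free in $U$. So the remaining term equals
  \begin{equation} \label{eq:flux}
    - 4 \int_{\abs{x} = r} \brk{\iota_{qx} h^{-}, \iota_{\nu} h^{+}} \, dS, \qquad \nu = x / \abs{x},
  \end{equation}
  for every small $r$. Letting $r \to 0$, we may replace $h^{+}$ by $h^{+}(0)$, and then by homogeneity we may take $r = 1$. For $\abs{x} = 1$ and a quaternion $\xi$, \eqref{eq:h-form} gives
  \[
    h^{-}(qx, \xi x) = 2 \Im (\bar{q} \xi), \qquad h^{+}(0)(x, \xi x) = - 2 u (\Im \xi) \bar{u}.
  \]
  Sum over $\xi = 1, i, j, k$, and use $\sum_{\xi} \xi \bar{u} \bar{\xi} = 4 \Re u$. We obtain
  \[
    \brk{\iota_{qx} h^{-}, \iota_{x} h^{+}(0)} = - 8 \sum_{\xi = i, j, k} \Re (q \, u \xi \bar{u} \bar{\xi}) = - 8 \Re \big( q (4 (\Re u) u - 1) \big).
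  \]
  The unit sphere has volume $2\pi^{2}$, so \eqref{eq:flux} equals $\Re (q \mathbf{f})$. This proves \eqref{eq:force}.

  \pfstep{Step~4: The kinetic energy} We work at the time $t_{n}$. Since the charge is zero,
  \[
    \En = \nrm{E}^{2} + 2 \int \chi \abs{F^{+}}^{2} + 2 \int (1 - \chi) \abs{F^{-}}^{2} - 2 \int \chi \brk{F \wedge F}.
  \]
  On an annulus containing the support of $d\chi$, choose a gauge with $\nrm{A}_{H^{1}} \aleq_{\Lambda, N} \kpp$. We may assume that the transformation from the gauge of Step~1 tends to the identity. As $\int \chi \brk{F \wedge F} = - \Egs + o(1)$, the left side of \eqref{eq:cs} equals $-\Egs$. Therefore
  \[
    \nrm{E}^{2} \leq \veps^{2} - 2 \int d\chi \wedge CS(A) - 2 \int \chi \abs{F^{+}}^{2} - 2 \int (1 - \chi) \abs{F^{-}}^{2}.
  \]
  Let $f$ be a weak limit of $\kpp^{-1} F(t_{n})$. On the annulus, $f = da$ for a weak $H^{1}$ limit $a$ of $\kpp^{-1} A$. By weak lower semicontinuity, $\limsup \kpp^{-2} \nrm{E}^{2} \leq \calW(f)$, where
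  \[
    \calW(f) = - 2 \int d\chi \wedge \brk{a \wedge da} - 2 \int \chi \abs{f^{+}}^{2} - 2 \int (1 - \chi) \abs{f^{-}}^{2}.
  \]
  This quadratic form does not depend on the choice of the primitive $a$.

  The form $g = f - h$ belongs to $L^{2}$ and is closed, so $g = d\gamma$ with $\gamma \in \dot{H}^{1}(\R^{4})$. We claim that
  \begin{equation} \label{eq:W}
    \calW(h + g) = \calW(h) - 2 \nrm{g^{-}}^{2}.
  \end{equation}
  By density we may take $\gamma \in C^{\infty}_{c}(U)$. After an integration by parts, the terms linear in $g$ are
  \[
    4 \int \chi \brk{g \wedge h} - 4 \int \chi \brk{g^{+}, h^{+}} - 4 \int (1 - \chi) \brk{g^{-}, h^{-}} = 4 \int \brk{d\gamma \wedge h^{-}} = 0.
  \]
  The quadratic terms give $-2 \nrm{g^{-}}^{2}$ in the same way. This proves \eqref{eq:W}.

  Integration by parts also gives $\calW(h^{+}) = \calW(h^{-}) = 0$. Let $a^{+}$ be a primitive of $h^{+}$ near the support of $\chi$, with $a^{+} = \frac12 \iota_{x} h^{+}(0) + O(\abs{x}^{2})$. Since $\brk{h^{+} \wedge h^{-}} = 0$, the mixed term is
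  \[
    \calW(h) = 4 \lim_{r \to 0} \int_{\abs{x} = r} \brk{a^{+} \wedge h^{-}} = - 2 \lim_{r \to 0} \int_{\abs{x} = r} \brk{\iota_{x} h^{+}(0), \iota_{\nu} h^{-}} \, dS = \tfrac12 \Re \mathbf{f},
  \]
  by the computation in Step~3. Together with \eqref{eq:W}, this proves \eqref{eq:kinetic}.
\end{proof}

\subsection{The ejection estimate}
\begin{proposition} \label{prop:eject}
  There is a universal constant $C_{0}$ with the following property. For every $\Lambda \geq 2$ there is $\dlt > 0$ such that, if \eqref{eq:near} and $\lmb_{-} \leq \Lambda \lmb_{+}$ hold on $[t_{0}, t_{1}]$, then
  \begin{equation} \label{eq:eject}
    \int_{t_{0}}^{t_{1}} \kpp^{2} \, dt \leq C_{0} \big( (\kpp \lmb_{-})(t_{0}) + (\kpp \lmb_{-})(t_{1}) \big).
  \end{equation}
  The same is true with the signs exchanged.
\end{proposition}
\begin{proof}
  \pfstep{Step~1: The pair cannot stay at rest} By \eqref{eq:slow}, there is a universal $c > 0$ such that $\lmb_{\pm}$ and $\kpp$ vary by at most a factor $\sqrt{2}$ on any interval $J = [t, t + c (\lmb / \kpp)(t)]$. We claim that for small $\dlt$,
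  \begin{equation} \label{eq:moving}
    \int_{J} \nrm{E}^{2} \, dt \geq c_{1} \int_{J} \kpp^{2} \, dt,
  \end{equation}
  with $c_{1} > 0$ universal. This statement is symmetric in the two signs, so in proving it we may assume that $\lmb_{-} \leq 2 \lmb_{+}$ on $J$.

  If the claim fails, there is a sequence with $\dlt_{n} \to 0$ for which the average of $\nrm{E}^{2}$ over $J_{n}$ is $o(\kpp^{2})$. Shrinking $J_{n}$ by at most half, we may also assume that $\nrm{E} = o(\kpp)$ at its endpoints. Then \eqref{eq:window} holds. Apply \eqref{eq:virial} with $Y = \chi \, q (x - X_{-})$, where $\chi$ and $X_{-}$ are frozen. On the support of $\chi$ we have $\abs{F} = w_{-} + O_{L^{2}}(\kpp)$, so
  \begin{equation} \label{eq:moment}
    \big\Vert \chi \abs{x - X_{-}} F \big\Vert \aleq \lmb_{-} + \rho \kpp \aleq \lmb_{-}.
  \end{equation}
  Thus $\int Y_{j} T_{0j} = o(\kpp \lmb) = o(\kpp^{2} \abs{J_{n}})$ at the endpoints. Since $\sigma$ is symmetric and trace free, the right side of \eqref{eq:virial} is $\Phi_{q} + O(\nrm{E}^{2})$. Hence the average of $\Phi_{q}$ is $o(\kpp^{2})$ for every $q$. For large $N$ this contradicts \eqref{eq:force}, because $\abs{\mathbf{f}} \geq 64\pi^{2}$.

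  Now tile $[t_{0}, t_{1}]$ by consecutive intervals of this kind. On the leftover piece the integral of $\kpp^{2}$ is $O(\mu(t_{1}))$. We obtain
  \begin{equation} \label{eq:step1}
    c_{1} \int_{t_{0}}^{t_{1}} \kpp^{2} \, dt \leq \int_{t_{0}}^{t_{1}} \nrm{E}^{2} \, dt + C \mu(t_{1}).
  \end{equation}

  \pfstep{Step~2: A virial functional for the instanton} We now use the time dependent cutoff $\chi$. Define a momentum, a center of energy and a virial by
  \[
    P_{j} = - \int \chi T_{0j}, \qquad
    Z = X_{-} + \Egs^{-1} \int \chi \, (x - X_{-}) T_{00}, \qquad
    \calV = - \int \chi \, (x - Z)_{j} T_{0j}.
  \]
  As in \eqref{eq:moment}, $\abs{Z - X_{-}} \aleq \lmb_{-}$, and
  \begin{equation} \label{eq:V-bound}
    \abs{\calV} \aleq \kpp \lmb_{-}
  \end{equation}
  with a universal constant.

  In the next computation $o(\cdot)$ refers to $\dlt \to 0$ with $\Lambda$ and $N$ fixed. By \eqref{eq:slow}, $\rho \abs{\rd_{t} \chi} \aleq_{\Lambda, N} \kpp^{1/2}$. Recall that the energy on the support of $\nabla \chi$ is $O_{\Lambda, N}(\kpp^{2})$, and note that $\int \chi T_{00} = \Egs + O(\kpp)$. The local conservation of energy then gives $\dot{Z} = P / \Egs + o(\kpp)$. By \eqref{eq:virial},
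  \[
    \dot{\calV} = 2 \int \chi \abs{E}^{2} - \frac{\abs{P}^{2}}{\Egs} + \Phi_{1} + O(\kpp^{2} / N) + o(\kpp^{2}).
  \]
  For a unit vector $v$ we have $\abs{\iota_{v} F^{-}}^{2} = \frac12 \abs{F^{-}}^{2}$. So Cauchy--Schwarz gives $\abs{P}^{2} \leq (2 \Egs + O(\kpp)) \int \chi \abs{E}^{2}$, and therefore
  \begin{equation} \label{eq:V-dot}
    \dot{\calV} \geq \Phi_{1} - \big( C / N + o(1) \big) \kpp^{2}.
  \end{equation}

  Intervals $J = [t, t + (\lmb \kpp^{-3/4})(t)]$ satisfy \eqref{eq:window} as $\dlt \to 0$. Fix $N$ large compared to $c_{1}^{-1}$. By \eqref{eq:V-dot}, \eqref{eq:force} and \eqref{eq:kinetic}, for small $\dlt$ the increment of $\calV$ over any such $J$ is at least
  \[
    2 \int_{J} \nrm{E}^{2} \, dt - c_{1} \int_{J} \kpp^{2} \, dt.
  \]
  Tiling $[t_{0}, t_{1}]$ by these intervals and using \eqref{eq:V-bound}, we get
  \[
    2 \int_{t_{0}}^{t_{1}} \nrm{E}^{2} \, dt \leq c_{1} \int_{t_{0}}^{t_{1}} \kpp^{2} \, dt + C (\kpp \lmb_{-})(t_{0}) + C (\kpp \lmb_{-})(t_{1}).
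  \]
  Combined with \eqref{eq:step1}, this is \eqref{eq:eject}.
\end{proof}

It remains to allow the two bubbles to exchange their roles.

\begin{proposition} \label{prop:length}
  There is a universal $\dlt_{0} > 0$ such that the following holds whenever \eqref{eq:near} is satisfied with $\dlt = \dlt_{0}$ on an interval $J$, bounded or not.
  \begin{enumerate}
  \item $J$ is the union of at most three intervals, on each of which
    \begin{equation} \label{eq:convex}
      \int_{t}^{t'} \kpp^{2} \, ds \aleq \mu(t) + \mu(t') \qquad \text{for all } t < t'.
    \end{equation}
  \item $D$ varies by at most a factor $2$ on $J$, and
    \begin{equation} \label{eq:length}
      \int_{J} \kpp \, dt \aleq \big( D^{2} \sup_{J} \mu \big)^{1/3} \aleq D \sup_{J} \kpp^{1/2}.
    \end{equation}
  \end{enumerate}
\end{proposition}
\begin{proof}
  We may assume that $D$ varies by at most a factor $4$ on $J$. Indeed, \eqref{eq:length} and \eqref{eq:slow} then bound its variation by $C \dlt_{0}^{1/2} D$, and a continuity argument applies. We rescale so that $D \simeq 1$.

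  First, \eqref{eq:convex} implies \eqref{eq:length}. To see this, let $\bar{\mu} = \sup \mu$ and $S_{i} = \set{2^{-i-1} \bar{\mu} < \mu \leq 2^{-i} \bar{\mu}}$. Applying \eqref{eq:convex} with $t, t' \in S_{i}$, we get $\int_{S_{i}} \kpp^{2} \aleq 2^{-i} \bar{\mu}$. Since $\kpp \ageq \mu^{2/3}$, it follows that $\int_{S_{i}} \kpp \aleq (2^{-i} \bar{\mu})^{1/3}$, and we sum over $i \geq 0$.

  Let $\lmb_{\max} = \max(\lmb_{+}, \lmb_{-})$ and $\omega = \lmb_{\max} / \lmb$. By Proposition~\ref{prop:eject}, \eqref{eq:convex} holds with the constant $C_{0}$ on intervals where $\lmb_{+} - \lmb_{-}$ does not change sign. It holds with the constant $C_{0} \Lambda$ on intervals where $\omega \leq \Lambda$.

  We claim that for a large universal $\Lambda$ there is no interval $J' \subseteq J$ with $\omega \leq \Lambda$ on $J'$, $\omega = \Lambda$ at both ends, and $\omega = 1$ somewhere. Suppose there is one, and let $L = \sup_{J'} \lmb_{\max}$. At the endpoints $\kpp \lmb_{\pm} \aleq L^{3} / \Lambda$. By \eqref{eq:eject} and $\abs{\dot{\mu}} \aleq \kpp^{2}$,
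  \[
    \sup_{J'} \mu \aleq L^{3} / \Lambda.
  \]
  Every $t \in J'$ is joined to a point where $\omega = 1$ by a subinterval of $J'$ on which $\lmb_{+} - \lmb_{-}$ does not change sign. At that point $\lmb_{\max} \simeq \mu^{1/3}$. On the subinterval \eqref{eq:length} holds with a constant independent of $\Lambda$. Hence $\lmb_{\max}(t) \aleq \sup_{J'} \mu^{1/3}$, which gives $L \aleq L \Lambda^{-1/3}$. This is impossible for large $\Lambda$.

  Fix such a $\Lambda$. By the claim, $\lmb_{+} - \lmb_{-}$ does not vanish on the convex hull of $\set{\omega \geq \Lambda}$. On either side of this hull we have $\omega < \Lambda$. This proves (1), and (2) follows.
\end{proof}

\section{Dynamics away from the pairs} \label{sec:far}
Here we show that a solution cannot stay away from the pairs unless its kinetic energy is bounded below on average. All solutions in this section are regular, with $\En \leq 3 \Egs$.

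\subsection{Coulomb gauges with small potential}
A Coulomb gauge on a ball is one in which $d^{\ast} A = 0$ and the normal component of $A$ vanishes on the boundary. On $\R^{4}$ we require $d^{\ast} A = 0$ and $A \in H^{\infty}$. Let $\nu_{0}$ be a small universal constant. In either case, if $\nrm{A}_{4} \leq \nu_{0}$ in a Coulomb gauge, then the system $d^{\ast} A = 0$, $dA = F - \frac12 [A \wedge A]$ gives
\begin{equation} \label{eq:coulomb}
  \nrm{A}_{4} + \nrm{\nabla A} \aleq \nrm{F},
\end{equation}
as well as higher order bounds. Moreover, the linearization $d^{\ast} d_{A}$ of the gauge condition is invertible modulo constants. So Uhlenbeck's continuity argument \cite[\S 2]{U2} applies: along a smooth curve of connections, a Coulomb gauge can be continued for as long as $\nrm{A}_{4} \leq \nu_{0}$. No smallness of the curvature is needed for this.

\begin{lemma} \label{lem:dispersed}
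  For every $0 < \nu \leq \nu_{0}$ there is $c(\nu) > 0$ with the following property. Suppose that the connections $A_{n} \in H^{\infty}$ have $\nrm{F_{n}}^{2} \leq 3 \Egs$, and that none of them has a Coulomb gauge on $\R^{4}$ with $\nrm{A_{n}}_{4} \leq \nu$. Then some rescaled weak limit has $\nrm{F_{\infty}} \geq c(\nu)$.
\end{lemma}
\begin{proof}
  Continue the Coulomb gauge of $A = A_{n}$ on the balls $B_{R}(0)$, starting from small $R$. Suppose that the $L^{4}$ norm never reaches $\nu$. Letting $R \to \infty$, we obtain a gauge transformation $O$ and a divergence free representative $\tilde{A}$ on $\R^{4}$ with $\nrm{\tilde{A}}_{4} \leq \nu$. Here $\nabla O \in L^{4}$ solves
  \[
    \nabla O = \nabla \Delta^{-1} \big( \rd_{j} (O A_{j}) - \tilde{A}_{j} \rd_{j} O \big).
  \]
  This is a contraction both in $L^{4}$ and in $L^{2} \cap L^{4}$. So $\nabla O \in L^{2}$, and $\tilde{A} \in H^{\infty}$ by elliptic regularity, contrary to the hypothesis.

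  Thus there is a ball, which we rescale to be the unit ball $B$, on which $A_{n}$ has a Coulomb gauge with $\nrm{A_{n}}_{L^{4}(B)} = \nu$. We use the refined Sobolev inequality
  \[
    \nrm{A}_{L^{4}(B)}^{2} \aleq \nrm{A}_{H^{1}(B)} \sup_{x \in B, \, r \leq 1} r^{-3} \int_{B \cap B_{r}(x)} \abs{A},
  \]
  which follows from \cite{PP} by reflection. With \eqref{eq:coulomb}, it gives $x_{n}$ and $r_{n}$ such that $r_{n} A_{n}(x_{n} + r_{n} \, \cdot)$ has a weak limit $a$ with $\nu^{2} \aleq \nrm{a}_{4} \leq \nu$. The limit is defined on a ball, a half-space or $\R^{4}$. It is divergence free, with vanishing normal component on the boundary. So \eqref{eq:coulomb} holds for $a$, and $\nrm{F[a]} \ageq \nu^{2}$. On its domain, $a$ is gauge equivalent to the corresponding rescaled weak limit of $A_{n}$.
\end{proof}

\begin{lemma} \label{lem:equi}
  There is a universal $\nu_{1} \in (0, \nu_{0})$ with the following property. Suppose that a solution is in the Coulomb gauge on $J \times \R^{4}$, with $\nrm{A}_{4} \leq \nu_{0}$. If $\nrm{A}_{4} \leq \nu_{1}$ at one end of $J$ and $\nrm{A}_{4} = \nu_{0}$ at the other, then
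  \[
    \int_{J} \nrm{E}^{2} \, dt \geq \nu_{1} \abs{J}.
  \]
\end{lemma}
\begin{proof}
  Otherwise, after scaling and time reversal, there is a sequence of solutions on $[0, 1]$ with
  \[
    \nrm{A(0)}_{4} \to 0, \qquad \nrm{A(1)}_{4} = \nu_{0}, \qquad \int_{0}^{1} \nrm{E}^{2} \, dt \to 0.
  \]
  In this gauge there is a temporal component $A_{0} \in \dot{H}^{1}$, and the equations read
  \[
    \rd_{t} A = E + d_{A} A_{0}, \qquad \rd_{t} E + [A_{0}, E] = - d_{A}^{\ast} F.
  \]
  Taking the divergence of the first one, we get $\nrm{\nabla A_{0}} + \nrm{\rd_{t} A} \aleq \nrm{E}$.

  Split $A = A^{l} + A^{h}$, where $A^{l}$ is the sharp Fourier projection to the unit cube. This projection is bounded on $L^{4}$. Uniformly in $t$, we have $\nrm{\nabla (A^{l}(t) - A^{l}(0))} \to 0$. Hence $\nrm{A^{l}(t)}_{4} \to 0$, and $\nrm{d A^{l}(t)}_{\infty} \to 0$ by Bernstein's inequality. Also, $A^{h}$ is bounded in $H^{1}$, $\nrm{A^{h}}_{4} \leq \nu_{0} + o(1)$, and $dA^{l}$ is orthogonal to $dA^{h}$. It follows that, uniformly in $t$,
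  \begin{gather}
    \En = \nrm{E}^{2} + \nrm{d A^{l}(0)}^{2} + \nrm{F[A^{h}]}^{2} + o(1), \qquad \nrm{F[A^{h}]} \simeq \nrm{\nabla A^{h}}, \label{eq:split} \\
    \int \brk{F, d_{A} A^{h}} \, dx \geq \tfrac12 \nrm{\nabla A^{h}}^{2} - o(1). \notag
  \end{gather}
  On the other hand,
  \[
    \frac{d}{dt} \int \brk{E, A^{h}} \, dx = - \int \brk{F, d_{A} A^{h}} \, dx + O(\nrm{E}^{2}), \qquad \Big\vert \int \brk{E, A^{h}} \, dx \Big\vert \aleq \nrm{E}.
  \]
  Integrating against a bump function in time, we find times at which both $\nrm{\nabla A^{h}}$ and $\nrm{E}$ tend to zero. By \eqref{eq:split}, $\En = \nrm{d A^{l}(0)}^{2} + o(1)$. Using \eqref{eq:split} again at $t = 1$, we get $\nrm{\nabla A^{h}(1)} \to 0$. Then $\nrm{A(1)}_{4} \to 0$, a contradiction.
\end{proof}

\subsection{The cost of an excursion}
Let $C_{1}$ be a large universal constant.

\begin{proposition} \label{prop:excursion}
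  For every sufficiently small $\dlt_{1} > 0$ there is $C(\dlt_{1})$ such that the following holds if $\veps$ is small enough depending on $\dlt_{1}$. Let $J$ be a compact interval with an endpoint $t_{\ast}$ such that
  \[
    \dd(t_{\ast}) = \dlt_{1}, \qquad \dd \geq \dlt_{1} \text{ on } J, \qquad \sup_{J} \dd \geq C_{1} \dlt_{1}.
  \]
  Then
  \begin{equation} \label{eq:excursion}
    \abs{J} + D(t_{\ast}) \leq C(\dlt_{1}) \int_{J} \nrm{E}^{2} \, dt.
  \end{equation}
\end{proposition}
\begin{proof}
  By symmetry we may assume that $J = [0, 1]$ and $t_{\ast} = 0$. By \eqref{eq:coercive}, $\kpp(0) \simeq \dlt_{1}$, and $\kpp$ at least doubles before $\dd$ first reaches $C_{1} \dlt_{1}$. For this to happen the parameters must move a distance $\ageq \lmb(0) \ageq \dlt_{1} D(0)$. So \eqref{eq:param} gives
  \begin{equation} \label{eq:D-small}
    \dlt_{1} D(0) \aleq \int_{0}^{1} \nrm{E} \, dt \aleq 1.
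  \end{equation}
  It therefore suffices to bound $\int_{0}^{1} \nrm{E}^{2} dt$ from below. Suppose that there is a sequence of solutions with $\veps_{n} \to 0$ and $\theta_{n} = 4 \int_{0}^{1} \nrm{E}^{2} dt \to 0$. By \eqref{eq:D-small}, $\theta_{n} > 0$ and $D(0) \to 0$.

  \pfstep{Step~1: A good time} Let $t_{n}$ minimize $\int_{0}^{t} \nrm{E}^{2} ds - \theta_{n} t$ on $[0, 1]$. Then $t_{n} \geq 3/4$, and
  \begin{equation} \label{eq:good}
    \int_{t}^{t_{n}} \nrm{E}^{2} \, ds \leq \theta_{n} (t_{n} - t) \qquad \text{for all } 0 \leq t \leq t_{n}.
  \end{equation}

  \pfstep{Step~2: The weak limits at that time are small} Let $a$ be a rescaled weak limit of $A_{n}(t_{n})$, taken at scales $r_{n}$. Rescale the solutions accordingly in space and time. On a small ball we use a time independent gauge transformation so that $A_{n}(t_{n}) \rightharpoonup a$ in $H^{1}$.

  Suppose first that $r_{n}$ is bounded. By \eqref{eq:good}, on a rescaled time interval of fixed length ending at $t_{n}$ we have $E_{n} \to 0$ in $L^{2}_{t, x}$. So $A_{n}(t) \to a$ in $L^{2}$ on the ball, uniformly in $t$. Since $F_{n}$ is bounded in $L^{2}$, it converges weakly to $F[a]$, and we can pass to the limit in \eqref{eq:ym}. Thus $a$ is harmonic. As $\dd(t_{n}) \geq \dlt_{1}$, Lemma~\ref{lem:one-two} shows that $a$ is flat.

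  Suppose next that $r_{n} \to \infty$. Then $A_{n}(0) - A_{n}(t_{n}) \to 0$ in $L^{2}$ after rescaling, so $F[a]$ is also the weak limit of the rescaled $F_{n}(0)$. At time $0$ we have $\abs{F} \leq w_{+} + w_{-} + O_{L^{2}}(\dlt_{1})$. The rescaled $w_{\pm}$ tend to zero weakly, because $D(0) \to 0$. Hence $\nrm{F[a]} \aleq \dlt_{1}$.

  If $\dlt_{1}$ is small compared to $c(\nu_{1})$, Lemma~\ref{lem:dispersed} now shows that for large $n$ the connection $A_{n}(t_{n})$ has a Coulomb gauge with $L^{4}$ norm at most $\nu_{1}$.

  \pfstep{Step~3: Conclusion} Continue this gauge backward in time. It cannot reach $t = 0$ with $\nrm{A}_{4} \leq \nu_{0}$. Indeed, at $t = 0$ there is a cutoff $\zeta$ which separates the two bubbles, with $\nrm{d\zeta}_{4} \aleq 1$ and $\int \zeta \brk{F \wedge F} = - \Egs + O(\dlt_{1})$; one takes a fixed radial cutoff in the coordinates used in the proof of Proposition~\ref{prop:pair}. In a global Coulomb gauge as above, the same integral would equal $- \int d\zeta \wedge CS(A) = O(\nu_{0})$.

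  So $\nrm{A}_{4}$ first reaches $\nu_{0}$ at some time $t \in [0, t_{n})$. Lemma~\ref{lem:equi} on $[t, t_{n}]$ contradicts \eqref{eq:good} for large $n$.
\end{proof}

\section{The one-pass theorem and the threshold dynamics} \label{sec:proofs}
We first record what Theorem~\ref{thm:OT} gives near the threshold.

\begin{lemma} \label{lem:liminf}
  For every $\eta > 0$ the following holds if $\veps$ is small enough. If the first alternative in Theorem~\ref{thm:OT} fails, then $\liminf_{t \to T_{+}} \dd(t) < \eta$.
\end{lemma}
\begin{proof}
  Let $Q$ be the harmonic connection in Theorem~\ref{thm:OT}.(2), let $k$ be its charge, and let $v$ be the velocity of the Lorentz transform. The time slices of the transformed solution have charge $k$ and energy $(1 - \abs{v}^{2})^{-1/2} \En(Q)$. They are local limits of slices of $A$, for which $\int e_{\pm} \leq \Egs + \veps^{2}/2$. By Fatou's lemma,
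  \[
    (1 - \abs{v}^{2})^{-1/2} \En(Q) + \abs{k} \Egs \leq 2 \Egs + \veps^{2}.
  \]
  Since $\En(Q) \geq \abs{k} \Egs$, Theorem~\ref{thm:gap} shows that $Q$ is gauge equivalent to some $Q^{\pm}_{p}$, and that $\abs{v} \aleq \veps$.

  Now suppose that the lemma fails for a sequence of solutions with $\veps_{n} \to 0$. By a diagonal argument we can choose times at which $\dd \geq \eta/2$, such that the slices have $Q^{+}$ or $Q^{-}$ as a rescaled weak limit. This contradicts Lemma~\ref{lem:one-two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one-pass}]
  Parts (2) and (3) follow from (1) and Lemma~\ref{lem:liminf}. To prove (1), we may assume that the solution is regular and that $\dlt = C_{1} \dlt_{1} \leq \dlt_{0}$, with $\dlt_{1}$ as in Proposition~\ref{prop:excursion}. The constants $L$, $\eta$ and $\veps_{\ast}$ will be chosen in this order, depending on $\dlt$. If (1) fails, then after shrinking the interval we have
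  \[
    \dd(t_{0}) = \dd(t_{1}) = \eta, \qquad \dd \geq \eta \text{ on } [t_{0}, t_{1}], \qquad \sup_{[t_{0}, t_{1}]} \dd > \dlt.
  \]
  Put $\calK = \int_{t_{0}}^{t_{1}} \nrm{E}^{2} dt$.

  \pfstep{Step~1: All lengths are bounded by $\calK$} Let $G$ be the union of those components of $\set{\dd > \dlt_{1}}$ on which $\dd$ exceeds $\dlt$. By uniform continuity there are finitely many of them, and there is at least one. Proposition~\ref{prop:excursion} applies to each of them, at either endpoint.

  The complement $G^{c}$ in $[t_{0}, t_{1}]$ consists of finitely many intervals, each of which shares an endpoint with a component of $G$. On $G^{c}$ we have $\eta \leq \dd \leq \dlt$. By \eqref{eq:coercive}, condition \eqref{eq:near} holds there if $\veps_{\ast}$ is small compared to $\eta$. So Proposition~\ref{prop:length} applies to each of these intervals. Summing up, we get $\calK > 0$ and
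  \begin{equation} \label{eq:all}
    \abs{G} + \int_{G^{c}} \kpp \, dt + \int_{t_{0}}^{t_{1}} \nrm{E} \, dt + D(t_{0}) \leq C_{\dlt} \calK.
  \end{equation}
  The constant does not depend on $\eta$.

  \pfstep{Step~2: Localization of the energy} Translate so that $X_{-}(t_{0}) = 0$, and let $R = L \calK$. At time $t_{0}$, the energy outside $B_{R/2}$ is $O(\eta^{2} + D(t_{0})^{4} / R^{4})$. Take a cutoff which vanishes on $B_{R/2}$ and equals $1$ outside $B_{R}$. Since $\abs{T_{0j}} \aleq \abs{E} \abs{F}$, the energy weighted by this cutoff changes at the rate $O(\nrm{E} / R)$. By \eqref{eq:all},
  \[
    \tau^{2} := \sup_{[t_{0}, t_{1}]} \int_{\abs{x} > R} T_{00} \, dx \aleq \eta^{2} + C_{\dlt} / L.
  \]

  \pfstep{Step~3: The virial identity} Apply \eqref{eq:virial} with $Y = \phi(x / R) \, x$, where $\phi = 1$ on $B_{1}$ and $\phi$ is supported in $B_{2}$. At $t_{0}$ and $t_{1}$ we have $\int Y_{j} T_{0j} = O(R \eta)$. Hence
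  \[
    \calK \aleq R \eta + \int_{t_{0}}^{t_{1}} \int_{\abs{x} > R} \big( \abs{E}^{2} + \abs{F^{+}} \abs{F^{-}} \big) \, dx \, dt.
  \]
  On $G$ the inner integral is at most $\tau^{2}$. On $G^{c}$ it is $O(\tau \kpp)$, by \eqref{eq:coercive}. Using \eqref{eq:all} once more, we arrive at
  \[
    \calK \aleq (L \eta + C_{\dlt} \tau) \calK.
  \]
  If $L$ is large and then $\eta$ is small, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Now $\veps = 0$, so Theorem~\ref{thm:one-pass} applies with every $\dlt > 0$. Suppose that the solution fails to be global and scattering in the future. By Theorem~\ref{thm:one-pass}.(2), $\dd(t) \to 0$ as $t \to T_{+}$.

  \pfstep{Step~1: Global existence and inelasticity} Proposition~\ref{prop:length} applies on an interval $[t_{0}, T_{+})$. By \eqref{eq:length} and \eqref{eq:slow}, $p_{\pm}(t)$ converge and $D(t) \to D_{\infty} > 0$. Since $\kpp \to 0$, at least one scale tends to zero. Thus $D_{\infty} = \abs{p_{+}^{\infty} - p_{-}^{\infty}}$. On the other hand,
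  \begin{equation} \label{eq:gronwall}
    \abs{\dot{\lmb}} \aleq \kpp \leq \lmb / D,
  \end{equation}
  so $\lmb$ cannot vanish in finite time. Hence $T_{+} = \infty$. By time reversal we obtain (1).

  If the solution scattered in neither direction, then $\dd(t) \to 0$ as $t \to \pm \infty$. Theorem~\ref{thm:one-pass}.(1) would give $\dd(0) \leq \dlt$ for every $\dlt > 0$. But $\dd(0) \geq \kpp(0) > 0$. This proves (2).

  \pfstep{Step~2: The rates} Let $m(t) = \int_{t}^{\infty} \kpp^{2} ds$. For large $t$, \eqref{eq:convex} holds on $[t, \infty)$. Since $\mu \to 0$ and $\abs{\dot{\mu}} \aleq \kpp^{2}$, we have
  \begin{equation} \label{eq:m}
    \mu(t) \leq \sup_{[t, \infty)} \mu \aleq m(t) \aleq \mu(t).
  \end{equation}

  Suppose that one scale has a limit $\lmb_{\infty} > 0$. Then $\kpp / \lmb \to \gamma = \lmb_{\infty} / D_{\infty}^{2}$. So $- \dot{m} = (\kpp / \lmb) \mu \simeq \gamma m$ and $m \simeq \gamma \lmb^{2}$, which gives (a).

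  Suppose that both scales tend to zero. By \eqref{eq:slow}, \eqref{eq:length} and \eqref{eq:m},
  \[
    \lmb_{\max}(t) \aleq \int_{t}^{\infty} \kpp \, ds \aleq (D^{2} \mu(t))^{1/3} = (\lmb^{2} \lmb_{\max})^{1/3}(t).
  \]
  Hence $\lmb_{+} \simeq \lmb_{-}$. Then $m \simeq \lmb^{3} / D_{\infty}^{2}$ and $- \dot{m} = \kpp^{2} \simeq (m / D_{\infty})^{4/3}$. Integrating, we get $m \simeq D_{\infty}^{4} / t^{3}$, which gives (b).
\end{proof}

\section{Construction of pure pairs} \label{sec:exist}
We obtain the solutions in Theorem~\ref{thm:exist} as weak limits of subthreshold solutions. For this we need the flow to be weakly continuous. We deduce this from the theorem of Krieger and Tataru \cite{KT}: for small data in $\dot{H}^{1} \times L^{2}$, the Coulomb gauge flow is global, bounded in $\dot{H}^{1} \times L^{2}$, and Lipschitz in $\dot{H}^{s} \times \dot{H}^{s-1}$ for $s < 1$ close to $1$.

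\begin{lemma} \label{lem:weak}
  Let $A_{n}$ be solutions in the temporal gauge on $[0, T]$, with bounded energy and with data bounded in $H^{1}_{loc} \times L^{2}_{loc}$. Suppose that for some $r > 0$ the energy of $A_{n}(t)$ in every ball of radius $r$ is less than a small universal constant. Then a subsequence converges weakly in $H^{1}_{loc} \times L^{2}_{loc}$, at each time, to a solution on $[0, T]$.
\end{lemma}
\begin{proof}
  By \cite[Theorem~1.22.(3)]{OT1}, $(A_{n}, E_{n})$ is bounded in $L^{\infty}_{t}(H^{1}_{loc} \times L^{2}_{loc})$. By \eqref{eq:ym}, a subsequence converges weakly at each time to some $(A, E)$. We must show that the limit is a solution in the sense of \cite{OT1}. By uniqueness in the temporal gauge it is enough to do so locally, in the domain of dependence of $\set{t_{0}} \times B_{r/2}(x_{0})$.

  Put $A_{n}(t_{0})$ in the Coulomb gauge on $B_{r}(x_{0})$. Using a cutoff and a right inverse of the divergence on an annulus, extend it from $B_{r/2}(x_{0})$ to a divergence free potential $a_{n}$ supported in $B_{r}(x_{0})$. Cut off the electric field as well, and correct the error in the constraint by means of \cite[Proposition~4.2]{OT1}. This does not change the field in $B_{r/2}(x_{0})$.

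  The resulting data $(a_{n}, e_{n})$ are small in $\dot{H}^{1} \times L^{2}$. The correction is given by an operator with kernel $O(\abs{x - x'}^{-3})$ acting on a compactly supported source. So $e_{n}$ and its derivatives are uniformly $O(\abs{x}^{-3})$ for large $x$. Consequently $(a_{n}, e_{n})$ is precompact in $\dot{H}^{s} \times \dot{H}^{s-1}$ for $0 < s < 1$. The same holds for the Coulomb gauge data $(a_{n}, \mathbb{P}(e_{n} + [a_{n}, A_{0, n}]))$, where $\mathbb{P}$ is the projection onto divergence free forms and the temporal component $A_{0, n}$ is bounded in $\dot{H}^{1}$.

  By \cite{KT}, along a subsequence the Coulomb gauge solutions converge, weakly in $\dot{H}^{1} \times L^{2}$ at each time, to the solution with the limiting data. In the domain of dependence they are gauge equivalent to $A_{n}$. The derivatives of the gauge transformations are bounded in $L^{\infty}_{t} L^{4}_{x}$, so the equivalence passes to the limit. Thus $A$ is gauge equivalent to a solution, which we may take to be in the temporal gauge \cite[Theorem~1.23]{OT1}. The gauge transformation is then independent of time and belongs to $H^{2}$. Hence $A$ itself is a solution.
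\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
  \pfstep{Step~1: Subthreshold approximations} For small $b > 0$, consider the connection which equals $Q^{-}_{(0, b)}$ in the unit ball, and its pullback under $x \mapsto x / \abs{x}^{2}$ outside. Explicitly, it is
  \[
    \min \Big( \frac{\abs{x}^{2}}{\abs{x}^{2} + b^{2}}, \, \frac{1}{1 + b^{2} \abs{x}^{2}} \Big) \frac{\Im (\bar{x} \, dx)}{\abs{x}^{2}}.
  \]
  It is topologically trivial, and its energy is $2 \int_{B_{1}} w_{(0, b)}^{2} < 2\Egs$. With $E = 0$ we have $\dd \to 0$ as $b \to 0$. By a M\"obius transformation we can move $(0, b)$ and $(0, b^{-1})$ to any two points at the same hyperbolic distance from each other. We thus obtain data with
  \[
    \En_{n} < 2\Egs, \qquad \dd_{n} \to 0, \qquad p_{\pm, n} \to p_{\pm}^{\infty}.
  \]
  By scaling we may assume that $\abs{p_{+}^{\infty} - p_{-}^{\infty}} = 1$.

  The corresponding solutions are global, by Theorem~\ref{thm:OT}. Fix a small universal $\dlt \leq \dlt_{0}$. In the past, each solution must reach $\dd = \dlt$. Otherwise \eqref{eq:length} would give $\dd \to 0$ along a sequence of times, and then $\En_{n} = 2\Egs$. After a time translation we therefore have solutions $A_{n}$ on $[0, t_{n}]$ with
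  \[
    \dd_{n}(0) = \dlt, \qquad \dd_{n} \leq \dlt \text{ on } [0, t_{n}], \qquad \dd_{n}(t_{n}) \to 0, \qquad p_{\pm, n}(t_{n}) \to p_{\pm}^{\infty}.
  \]

  \pfstep{Step~2: Uniform bounds} By Proposition~\ref{prop:length}, $D \simeq 1$ on $[0, t_{n}]$ and $\int_{0}^{t_{n}} \dd_{n} \, dt \aleq 1$. By \eqref{eq:gronwall}, $\lmb(t) \ageq \dlt e^{-Ct}$. In particular $t_{n} \to \infty$.

  Given $\dlt' > 0$, let $\eta$ be the corresponding constant in Theorem~\ref{thm:one-pass}. There is a time before $C / \eta$ at which $\dd_{n} \leq \eta$. Hence, by that theorem and \eqref{eq:length}, for large $n$,
  \begin{equation} \label{eq:uniform}
    \dd_{n}(t) \leq \dlt', \qquad \abs{p_{\pm, n}(t) - p_{\pm, n}(t_{n})} \aleq \sqrt{\dlt'} \qquad \text{for } C / \eta \leq t \leq t_{n}.
  \end{equation}

  \pfstep{Step~3: The limit} The energy density is $w_{+}^{2} + w_{-}^{2}$ up to an error $O(\dlt)$ in $L^{1}$. By \cite[Theorem~1.5]{OT1}, we can choose gauges in which the data at $t = 0$ are bounded in $H^{1}_{loc} \times L^{2}$. By the lower bound for $\lmb$, Lemma~\ref{lem:weak} applies on every bounded time interval. Along a subsequence, $A_{n}$ therefore converges weakly at each time to a solution $A$ on $[0, \infty)$, with $\En \leq 2\Egs$. We may also assume that $p_{\pm, n}(t)$ converges locally uniformly to some $\tilde{p}_{\pm}(t) \in \R^{4} \times (0, \infty)$.

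  Fix $t \geq C / \eta$. The connections $Q_{\pm}$ associated with $A_{n}(t)$ by Proposition~\ref{prop:pair} are locally bounded in $L^{4}$. So the gauge transformations to their explicit forms are locally bounded in $W^{1, 4}$, and their curvatures converge strongly in $L^{2}_{loc}$ along a subsequence. Passing to the limit in \eqref{eq:pair} and \eqref{eq:uniform}, we find that $A$ satisfies
  \[
    \nrm{E(t)} + \sum_{\pm} \big\Vert \abs{F^{\pm}(t)} - w_{\tilde{p}_{\pm}(t)} \big\Vert \aleq \dlt', \qquad
    \abs{\tilde{p}_{\pm}(t) - p_{\pm}^{\infty}} \aleq \sqrt{\dlt'}.
  \]
  Here $\dlt'$ is arbitrary, and the energy and the charge are conserved. Hence $A$ is topologically trivial and $\En = 2\Egs$. Its barycenters are within hyperbolic distance $O(\dlt')$ of $\tilde{p}_{\pm}(t)$. Therefore $p_{\pm}(t) \to p_{\pm}^{\infty}$ and $\dd(t) \to 0$ as $t \to \infty$.
\end{proof}

\end{document}
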